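# The complexity of sum-of-squares proofs on the Boolean hypercube

Claude

*Autonomous unpublished manuscript*

**Abstract.** O'Donnell asked whether degree-$d$ sum-of-squares (SOS) proofs can be found in time $n^{O(d)}$. We prove three results about this question on the Boolean hypercube.

1. Deciding whether a 3-CNF formula has a degree-4 SOS refutation is equivalent to general exact semidefinite feasibility. This remains true when the alternative is that the formula has no refutation of degree $n^{1/5}$.
2. Some 3-CNF formulas have constant-degree refutations, although all their refutations have bit size at least $2^{n^{1/6}}$. This answers a question of Hakoniemi.
3. Every Boolean system can be repaired in time $n^{O(d)}$. After adding certified equations that do not change its solution set, its SOS relaxation is solvable to any accuracy in polynomial time, with exact rational certificates.

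## 1. Introduction

Dressler, Kurpisz and de Wolff [DKW] studied sums of nonnegative circuit polynomials (SONC) on the hypercube because it was not known whether degree-$d$ SOS certificates can be found in time $n^{O(d)}$. They asked whether SONC could serve as an alternative. Their hierarchy was later shown to be equivalent to a version of Sherali–Adams [KW]. Two questions remained:

- How hard is constant-degree SOS on the hypercube?
- Is there a certificate that is at least as strong and can always be found efficiently?

### Previous results

*Lower bounds.* O'Donnell [OD] showed that low-degree SOS proofs may need doubly exponential coefficients. Raghavendra and Weitz [RW] gave a Boolean example. Hakoniemi [Hak] gave Boolean quadratic equations with degree-2 refutations, all of whose refutations have exponential bit size. His result also covers polynomial calculus resolution over the rationals (PCR/$\mathbb Q$).

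These Boolean examples use wide knapsack constraints. Hakoniemi's main open question was whether the same can happen for CNF formulas. The examples also say nothing about the difficulty of *deciding* whether a proof exists. Bortolotti, Mastrolilli and Vargas [BMV] pose that decision problem for constraint satisfaction. Degree automatability is still listed as open in [BM].

*Upper bounds.* Polynomial-time algorithms are known under additional hypotheses [RW, GPS, BMV, Mas]. The main algebraic criteria require that all low-degree polynomials vanishing on the solution set can be derived or computed. Computing them is NP-hard in general, because it decides feasibility.

### New results

Let SDF be *exact semidefinite feasibility*: given symmetric integer matrices $A_0,\dots,A_\nu$, is $A_0+\sum_i u_iA_i\succeq0$ for some real $u$? SDF is at least as hard as PosSLP, and hence as sum of square roots and polynomial identity testing [TV, ABKM]. It is not known to be in NP. See [Mei] for a recent upper bound in the counting hierarchy.

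**Theorem 1.** There is a polynomial-time map from SDF instances to 3-CNF formulas $F$ with the following properties, where $n$ is the number of variables of $F$.

- If the instance is infeasible, then $F$ has an SOS refutation of degree 4.
- If the instance is feasible, then $F$ has no SOS refutation of degree at most $n^{1/5}$.

Consequently, for each fixed $d\ge2$, feasibility of the degree-$2d$ SOS relaxation of 3-SAT is polynomial-time many-one equivalent to SDF.

**Corollary 2.**

(a) For fixed $d\ge 2$, approximating the value of the degree-$2d$ SOS relaxation within $1/3$ is SDF-hard. This holds even when the constraints form a satisfiable 4-CNF and the objective is a single variable.

(b) Deciding whether the Lovász number of an unweighted graph is at least a given integer is many-one equivalent to SDF. The same holds for every fixed level of the Lasserre hierarchy for stable sets.

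**Theorem 3.** For infinitely many $n$ there is a 3-CNF formula in $n$ variables with the following properties.

- It has SOS and PCR/$\mathbb Q$ refutations of constant degree with $\mathrm{poly}(n)$ monomials.
- Every SOS or PCR/$\mathbb Q$ refutation of it, of any degree, has bit size at least $2^{n^{1/6}}$.

Both obstacles disappear when SOS is given one extra rule: *an integer polynomial of absolute value less than 1 is zero.*

**Theorem 4.** There is a deterministic algorithm that takes $d$ and any rational system $P$ of polynomial equations and inequalities on $\{0,1\}^n$, and runs in time $\mathrm{poly}(n^d,\mathrm{size}\,P)$. It outputs integer polynomials $h_1,\dots,h_k$ of degree at most $2d$. For each $i$ it also outputs rational degree-$2d$ SOS proofs of $-\frac34\le h_i\le\frac34$ from $P\cup\{h_1=\dots=h_{i-1}=0\}$. Thus
$$P'=P\cup\{h_1=\dots=h_k=0\}$$
has the same Boolean solutions as $P$. Moreover, one of the following occurs.

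(a) The algorithm outputs a rational degree-$2d$ refutation of $P'$.

(b) The algorithm outputs a rational degree-$2d$ pseudoexpectation for $P'$. In this case, given any rational $f$ of degree at most $2d$ and any $\varepsilon=2^{-s}$, one can compute a rational degree-$2d$ pseudoexpectation $L$ for $P'$ and a rational degree-$2d$ proof of $f\ge L(f)-\varepsilon$ from $P'$. This takes time $\mathrm{poly}(n^d,\mathrm{size}\,P,\mathrm{size}\,f,s)$.

All outputs satisfy their constraints exactly, and there is no hypothesis on $P$. The theorem has these immediate consequences.

- If $P$ has a degree-$2d$ refutation, however large its coefficients, then case (a) occurs.
- If $f\ge0$ has a degree-$2d$ proof from $P$, we find a proof of $f+\varepsilon\ge0$ from $P'$ in the same degree.
- Every promise constraint satisfaction problem that is decided by a fixed level of SOS is in P.

Theorem 1 is an equivalence and does not settle whether SDF is in P. We have not optimized the exponents $1/5$ and $1/6$.

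### Methods and credit

The main new tool is Lemma 7, a 3-CNF encoding of a cardinality constraint that preserves pseudoexpectations with no loss of degree. It avoids computing partial sums, whose bits would let SOS reason about integrality. Instead it passes the input through a long chain of permutation networks.

The construction is inspired by Kilian's randomization [Kil] and by private circuits [ISW]. Its analysis uses a decomposition of Efron–Stein type. The idea of simulating real numbers by knapsack pseudoexpectations comes from [RW]. Rescaling a semidefinite program by repeated squaring is known. For instance, [BCN] use it to show that testing uniqueness of an optimum of the Max-Cut relaxation is equivalent to SDF. Theorem 4 adapts the combination of the ellipsoid method and Diophantine approximation that Grötschel, Lovász and Schrijver [GLS] developed for polyhedra.

## 2. Preliminaries

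Polynomials in Boolean variables are treated as functions on the cube and are written multilinearly. We write $x_S=\prod_{i\in S}x_i$, and $R_e$ for the space of polynomials of degree at most $e$. The norm $\|p\|$ is the sum of the absolute values of the coefficients. It is submultiplicative.

A *system* consists of equations $h=0$ and inequalities $g\ge0$, always including $1\ge0$. A clause is identified with the indicator $C$ of its falsifying assignment and gives the equation $C=0$. A 3-CNF has at most three literals per clause.

A *degree-$2d$ SOS proof* of $f\ge0$ is an identity
$$f=\sum_i c_is_i^2g_i+\sum_j a_jh_j,$$
where the $g_i$ and $h_j$ come from the system, $c_i\ge0$, $2\deg s_i+\deg g_i\le2d$, and $\deg a_j+\deg h_j\le 2d$. A *refutation* is a proof of $-1\ge0$.

A *degree-$2d$ pseudoexpectation* is a linear map $L:R_{2d}\to\mathbb R$ with $L(1)=1$, $L(s^2g)\ge0$ and $L(ah)=0$, under the same degree bounds. For fixed $d$, its existence is an SDF instance of polynomial size.

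If $S=A\cup B$ with $|A|,|B|\le d$, then
$$1\pm x_S=\tfrac12(x_A\pm x_B)^2+\tfrac12(1-x_A)^2+\tfrac12(1-x_B)^2. \tag{1}$$
Hence $\|p\|\pm p\ge0$ has a degree-$2d$ proof for every $p\in R_{2d}$, and pseudoexpectations satisfy $|L(p)|\le\|p\|$. We use the following standard form of duality.

**Lemma 5.** Let $\mathcal C\subseteq R_{2d}$ be a convex cone that contains $s^2$ for all $s\in R_d$ but does not contain $-1$. Then some linear $L$ with $L(1)=1$ is nonnegative on $\mathcal C$. In particular, a system has either a refutation or a pseudoexpectation of degree $2d$, and not both.

*Proof.* Since $\mathcal C\ne R_{2d}$, some nonzero linear $L$ is nonnegative on $\mathcal C$. By (1), $|L(p)|\le\|p\|L(1)$ for all $p$. So $L(1)>0$, and we can normalize. ∎

We also need an approximate notion. An *$\eta$-pseudoexpectation* of degree $2d$ for a system of equations is a linear $L:R_{2d}\to\mathbb R$ with $L(1)=1$ and
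$$L(p^2)\ge-\eta\|p\|^2\quad(\deg p\le d),\qquad |L(ah)|\le\eta\|a\|\quad(\deg a+\deg h\le2d),$$
where $h$ ranges over the equations. For $\eta=0$ this is a pseudoexpectation.

## 3. Encoding equations as clauses

### 3.1 Polynomials vanishing on a slice

Let $z_1,\dots,z_N$ be distinct variables among the variables $x$, with $N\ge2$. Put $h=\sum_i z_i-k$, where $k$ is an integer.

**Lemma 6.** Suppose $e\le k\le N-e$, and suppose $p\in R_e$ vanishes wherever $h$ does. Then $p=ah$ with $\deg a\le e-1$ and $\|a\|\le N^e\|p\|$.

*Proof.* Expand $p$ in the variables other than $z$ and treat each coefficient separately. We may therefore assume that $p$ depends only on $z$ and that $e=\deg p$. For $|S|<e$ we have
$$z_S=\frac{1}{k-|S|}\Big(\sum_{i\notin S}z_{S\cup\{i\}}-hz_S\Big).$$
Repeated use of this identity gives $p=p_0+ah$. Here $p_0$ is homogeneous of degree $e$, $\deg a\le e-1$, and
$$\|a\|\le(1+N+\dots+N^{e-1})\|p\|\le N^e\|p\|.$$
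The polynomial $p_0$ vanishes on all vectors of weight $k$. For $e\le k\le N-e$, the inclusion matrix of $e$-sets versus $k$-sets has rank $\binom Ne$ [Got]. Hence $p_0=0$. ∎

### 3.2 The gadget

A *switch* has a control variable $s$, input wires $a,b$ and output wires $a',b'$, all Boolean. It requires $(a',b')=(a,b)$ if $s=0$, and $(a',b')=(b,a)$ if $s=1$. This is expressed by eight clauses of width three. Each of
$$(1-s)(a-a'),\quad(1-s)(b-b'),\quad s(a-b'),\quad s(b-a')$$
is a difference of two of these clauses. The sum of the four expressions is $a+b-a'-b'$.

Let $N$ be a power of two. The Beneš network [Ben] has $N$ inputs, $N$ outputs and $O(N\log N)$ switches, and it realizes every permutation $\pi\in S_N$. Fix one setting of the controls for each $\pi$. The *internal* variables of a network are its controls and its wires other than the inputs and outputs.

Let $\Omega\subseteq\{0,1\}^N$ be the set of vectors of weight $k$, and fix $w^*\in\Omega$. Put $\ell=(d+1)^2$. The formula $G(z,k)$ consists of $\ell$ networks in series:
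$$z=w^0\longrightarrow w^1\longrightarrow\cdots\longrightarrow w^\ell.$$
Network $j$ has input layer $w^{j-1}$ and output layer $w^j$. Unit clauses require $w^\ell=w^*$. All variables except $z$ are new. Telescoping gives
$$h=\sum_{\text{switches}}(a+b-a'-b')+\sum_i(w_i^\ell-w_i^*). \tag{2}$$
So $h$ is a linear combination of the clauses. The next lemma shows that the clauses tell degree-$2d$ SOS nothing more about $x$.

**Lemma 7 (extension).** Let $d\ge1$ and $2d\le k\le N-2d$. Let $P$ be a system of equations in $x$ that contains $h=0$. Every degree-$2d$ $\eta$-pseudoexpectation $L$ for $P$ extends to a degree-$2d$ $\eta'$-pseudoexpectation for $P\cup G(z,k)$, with $\eta'=(5N)^{2d}\eta$.

*Proof.* Let $X$ be the set of Boolean $x$ with $h(x)=0$. These points need not satisfy the rest of $P$.

**Step 1: a random solution of the gadget.** Fix $x\in X$ and put $w^0=z$ and $w^\ell=w^*$. Choose $w^1,\dots,w^{\ell-1}$ independently and uniformly from $\Omega$. Then choose each $\pi_j$ independently and uniformly among the permutations taking $w^{j-1}$ to $w^j$, and set network $j$ accordingly. The resulting assignment satisfies $G(z,k)$. Write $\mathbb E_x$ for expectation over these choices.

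A *segment* is a run of consecutive networks $a+1,\dots,b$. Its *interior variables* are the internal variables of these networks together with the layers $w^{a+1},\dots,w^{b-1}$.

Condition on the end layers $w^a,w^b$, and fix a network $j$ in the segment. We claim that the permutations
$$\pi=(\pi_i)_{a<i\le b,\ i\ne j}$$
are independent and uniform in $S_N$, whatever the end layers are.

Indeed, any vector of $\Omega$ is taken to any other by exactly $k!(N-k)!$ permutations. So for $i<j$ we may sample forwards from $w^a$, choosing $\pi_i$ uniformly and setting $w^i=\pi_iw^{i-1}$. For $i>j$ we may sample backwards from $w^b$ in the same way. This proves the claim.

Given $\pi$, every interior variable that is not internal to network $j$ equals a constant or a fixed coordinate of $w^a$ or $w^b$. This gives the following property.

> **(Cut)** Suppose a polynomial $p$ contains no internal variable of network $j$. Then, as a random variable, $p$ equals a polynomial $p^\pi$ that contains no interior variable of the segment. We have $\deg p^\pi\le\deg p$ and $\|p^\pi\|\le\|p\|$. The distribution of $\pi$ does not depend on anything outside the interior of the segment.

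When the segment is the whole chain, we also substitute $w^\ell=w^*$. Then $p^\pi$ is a polynomial in $x$ alone.

**Step 2: the functional.** Let $m$ be a monomial of degree at most $2d$ in the new variables. Since $\ell>2d$, some network has no internal variable in $m$. Apply (Cut) to the whole chain at the first such network, and put $Tm=\mathbb E_\pi m^\pi$.

Extend $T$ linearly over the polynomials in $x$. Then $T$ fixes the polynomials in $x$, increases neither degree nor norm, and satisfies
$$(Tp)(x)=\mathbb E_x[p]\qquad(x\in X,\ \deg p\le2d).$$
Define $L'=L\circ T$.

If $q$ is an equation of $P$, then $T(aq)=q\,Ta$, so $|L'(aq)|\le\eta\|a\|$.

If $C$ is a clause of the gadget, then $T(aC)$ vanishes on $X$ and has norm at most $8\|a\|$. Lemma 6 gives $|L'(aC)|\le8N^{2d}\eta\|a\|\le\eta'\|a\|$.

**Step 3: positivity.** Let $\deg p\le d$. The polynomial $p$ may involve every network, so (Cut) does not apply to it directly. We split it into orthogonal pieces to which (Cut) does apply.

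Divide the chain into $d+1$ segments of $d+1$ networks each, called *blocks*. Let $E_\beta$ be the conditional expectation that averages over the interior of block $\beta$ and keeps everything else fixed. Given the end layers of all blocks, their interiors are independent. So, for each $x\in X$, the $E_\beta$ are commuting orthogonal projections for the inner product $\mathbb E_x[fg]$.

A monomial of degree at most $d$ has two properties.

- It avoids the interior of some block. It is therefore fixed by some $E_\beta$, and so it is annihilated by $\prod_\beta(I-E_\beta)$.
- In every block $\beta$, it avoids the internal variables of some network. By (Cut), its image under $E_\beta$ is represented by a polynomial of degree at most $d$ and norm at most 1 that has no interior variable of block $\beta$. The same polynomial works for all $x\in X$.

Put
$$p_\beta=E_\beta\prod_{\gamma<\beta}(I-E_\gamma)\,p\qquad(\beta=1,\dots,d+1).$$
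By the first property, $p=\sum_\beta p_\beta$ as random variables. The pieces are pairwise orthogonal, because for $\beta<\beta'$ the projection $E_\beta$ fixes $p_\beta$ and annihilates $p_{\beta'}$.

By the second property, $p_\beta$ is represented by a polynomial of degree at most $d$ and norm at most $2^d\|p\|$ that has no interior variable of block $\beta$. Apply (Cut) to $p_\beta$, using the whole chain and any network of block $\beta$. For $x\in X$ we obtain
$$T(p^2)(x)=\sum_\beta\mathbb E_x[p_\beta^2]=\sigma(x),\qquad\text{where }\ \sigma=\sum_\beta\mathbb E_\pi\big[(p_\beta^\pi)^2\big].$$

The polynomial $\sigma$ is a nonnegative combination of squares of polynomials in $x$ of degree at most $d$. Since $(d+1)4^d\le8^d$, we have
$$\|\sigma\|\le8^d\|p\|^2,\qquad L(\sigma)\ge-8^d\eta\|p\|^2.$$
By Lemma 6, $T(p^2)-\sigma=ah$ with $\deg a\le2d-1$ and $\|a\|\le2\cdot8^dN^{2d}\|p\|^2$. Therefore
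$$L'(p^2)\ge-3\cdot8^dN^{2d}\eta\|p\|^2\ge-\eta'\|p\|^2.\qquad∎$$

### 3.3 Quadratic systems

**Proposition 8.** Let $P$ consist of $r$ equations $q=0$ of degree at most 2 with integer coefficients. Let $W=\sum_q\|q\|$ and $d\ge2$. In time $\mathrm{poly}(W,r,d)$ one can construct a 3-CNF $F$ with $O(d^2(W+rd)\log(W+d))$ variables and clauses such that the following hold.

(i) $F$ is a conjunction of *constraints*, each on at most five variables. Every $q$ is a sum of polynomials of degree at most 2, each of which is a linear combination of the clauses of one constraint.

(ii) If $P$ has a degree-$4d$ $\eta$-pseudoexpectation, then $F$ has a degree-$2d$ $\eta'$-pseudoexpectation with $\eta'=(W+d)^{O(rd)}\eta$.

*Proof.* For each $q=\sum_m c_m m$, form a list of polynomials as follows.

- If $c_m>0$, include $c_m$ copies of the monomial $m$.
- If $c_m<0$, include $|c_m|$ copies of $1-m$.
- Append $2d$ ones and at least $2d$ zeros, so that the length $N$ is a power of two with $N\le2(\|q\|+4d)$.

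Call the list $\varphi_1,\dots,\varphi_N$. Then $q=\sum_i\varphi_i-k$, where
$$k=2d+\sum_{c_m<0}|c_m|\in[2d,N-2d].$$

Introduce new variables $z_i$. Express the definition $z_i=\varphi_i$ by one clause for each violating assignment to its at most three variables. Then add $G(z,k)$. The constraints of $F$ are the definitions, the switches and the unit clauses.

The polynomial $z_i-\varphi_i$ is a linear combination of its defining clauses. So (i) follows from (2) and the identity
$$q=\Big(\sum_iz_i-k\Big)-\sum_i(z_i-\varphi_i).$$

For (ii), compose the given functional with the substitution $z_i\mapsto\varphi_i$. This substitution at most doubles degrees, and it multiplies the norm of a degree-$e$ polynomial by at most $2^e$. It sends the defining clauses to 0 and sends $\sum_iz_i-k$ to $q$. We obtain a degree-$2d$ $(4^d\eta)$-pseudoexpectation for the defining clauses and the $r$ cardinality equations. Now apply Lemma 7 once for each of these equations. ∎

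### 3.4 Simulating real numbers

We use Grigoriev's theorem [Gri]. Suppose $2e<M$, and let $\kappa$ be real with $e-1<\kappa<M-e+1$. Then
$$x_S\mapsto\prod_{i=0}^{|S|-1}\frac{\kappa-i}{M-i}$$
is a degree-$2e$ pseudoexpectation for $x_1+\dots+x_M=\kappa$.

Let $\mathcal Q$ be a system of equations of degree at most 2 in *real* variables $t_i$. Let $\mathcal Q^{(d)}$ be the Boolean system obtained by substituting
$$t_i=x_{i,1}+\dots+x_{i,8d}-4d.$$
This preserves the degree of each equation and multiplies its norm by $O(d^2)$.

**Lemma 9.** Suppose a point $\tau$ with coordinates in $[-1,1]$ satisfies $|Q(\tau)|\le\eta$ for all $Q\in\mathcal Q$. Then $\mathcal Q^{(d)}$ has a degree-$4d$ $\eta$-pseudoexpectation.

*Proof.* Let $L$ be the product of Grigoriev's functionals with $M=8d$, $e=2d$ and $\kappa=4d+\tau_i$. Its moment matrix is a principal submatrix of a tensor product of positive semidefinite matrices. So $L$ is nonnegative on squares.

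We also have $L(a(t_i-\tau_i))=0$ whenever $\deg a<4d$. Write $Q-Q(\tau)=\sum_ib_i(t_i-\tau_i)$ with $\deg b_i<\deg Q$. For $\deg a+\deg Q\le4d$, this gives
$$|L(aQ)|=|Q(\tau)L(a)|\le\eta\|a\|.\qquad∎$$

## 4. Equivalence with semidefinite feasibility

### Proof of Theorem 1

Let $A_0,\dots,A_\nu$ be an SDF instance. By Porkolab and Khachiyan [PK], if it is feasible, it has a solution with all $|u_i|\le2^{2^m}$, where $m$ is a fixed polynomial in the input length. Let $B$ be the least positive integer such that $2^B$ exceeds the sum of the absolute values of all matrix entries.

Define a system $\mathcal Q$ in real variables $t_i$, $v_{i,j}$ and a square matrix $Y$ of variables:
$$2t_0=1,\qquad t_{i+1}=t_i^2\quad(0\le i<m),\qquad v_{0,0}=t_m,$$
$$2v_{i,j+1}=v_{i,j}\quad(0\le i\le\nu,\ 0\le j<B),\qquad M(v)=YY^{\mathsf T}.$$
Here $M(v)$ is obtained from $2^{-B}\sum_{i=0}^\nu v_{i,0}A_i$ by expanding the matrix entries in binary and replacing $2^{-j}v_{i,0}$ by $v_{i,j}$. Thus $\mathcal Q$ has polynomial size, and its coefficients are integers of absolute value at most 2.

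**Claim A.** If the instance is feasible, then $\mathcal Q$ has a solution with all coordinates in $[-1,1]$.

Take $t_i=2^{-2^i}$ and $v_{i,j}=2^{-j}t_mu_i$, where $u_0=1$. Then $M(v)$ is positive semidefinite, with diagonal entries at most 1. Let $Y$ be its square root. This proves Claim A.

**Claim B.** Suppose a linear functional $L$ on polynomials of degree at most 2 has $L(1)=1$, is nonnegative on squares, and vanishes on every equation of $\mathcal Q$. Then the instance is feasible.

We have $L(t_0)=1/2$ and $L(t_{i+1})=L(t_i^2)\ge L(t_i)^2$. Hence $L(v_{0,0})>0$. Moreover,
$$\sum_iL(v_{i,0})A_i=2^BL(YY^{\mathsf T})\succeq0.$$
Dividing by $L(v_{0,0})$ gives a solution. This proves Claim B.

Let $\omega$ be the total norm of $\mathcal Q$, increased if necessary to exceed a large constant. Put $d=\omega^2$. Let $F$ be the formula that Proposition 8 gives for $\mathcal Q^{(d)}$. It has $O(d^{4.5}\log d)$ variables and clauses, so $n\le d^5$.

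Suppose the instance is feasible. Claim A, Lemma 9 and Proposition 8(ii), all with $\eta=0$, give a degree-$2d$ pseudoexpectation for $F$. Since $2d\ge n^{1/5}$, there is no refutation of degree at most $n^{1/5}$.

Suppose the instance is infeasible. Consider the cone in $R_2$ generated by the squares of affine functions and by $\pm q$ for $q\in\mathcal Q^{(d)}$. By Claim B and Lemma 5, this cone contains $-1$. Proposition 8(i) then gives
$$-1=\sum_is_i^2+\sum_{C\in F}c_CC, \tag{3}$$
with affine $s_i$ and real scalars $c_C$. This is a refutation of degree at most 4.

For any fixed level of the hierarchy we may take $d$ to be at least that level. The reverse reduction was noted in Section 2. ∎

### Proof of Corollary 2

(a) Add the literal $\neg b$ to every clause of $F$, where $b$ is a new variable, and maximize $b$. The new formula is satisfied by $b=0$.

If the SDF instance is feasible, substituting $b=1$ and using the pseudoexpectation for $F$ gives value 1. If it is infeasible, multiplying (3) by $b$ gives
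$$-b=\sum_i(bs_i)^2+\sum_C c_C\,bC.$$
This is a degree-4 proof, so the value is 0.

(b) Let $\mathrm{las}_t(H)$ be the maximum of $L(\sum_u y_u)$ over degree-$2t$ pseudoexpectations for the equations $y_uy_{u'}=0$, where $uu'$ ranges over the edges of $H$. Then $\mathrm{las}_1$ is the Lovász number [Lau]. For fixed $t$, the condition $\mathrm{las}_t(H)\ge\kappa$ is an SDF instance.

For hardness, let $\kappa$ be the number of constraints of $F$, and let $H$ be the usual conflict graph. Its vertices are the pairs consisting of a constraint and a satisfying assignment to its variables. Two vertices are adjacent if they disagree on a variable.

Suppose the SDF instance is feasible, and take $d\ge5t$. Replace each $y_u$ by the indicator of its assignment, which has degree at most 5, and apply the pseudoexpectation for $F$. Each constraint contributes 1, because indicators of violating assignments are multiples of clauses. So $\mathrm{las}_t(H)\ge\kappa$.

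Conversely, suppose $\mathrm{las}_t(H)\ge\kappa$. Factoring the degree-2 moment matrix gives a unit vector $e$ and vectors $v_u$ such that:

- $\langle e,v_u\rangle=|v_u|^2$;
- adjacent vertices have orthogonal vectors;
- $\sum_u|v_u|^2\ge\kappa$.

The vertices of a constraint $c$ form a clique, so
$$0\le\Big|e-\sum_{u\in c}v_u\Big|^2=1-\sum_{u\in c}|v_u|^2.$$
Summing over $c$ forces equality for every $c$.

For a variable $i$ of $c$, let $X_{c,i}$ be the sum of the $v_u$ over those $u\in c$ that set $i$ to 1. If $i$ occurs in $c$ and $c'$, possibly with $c=c'$, then $\langle X_{c,i},e-X_{c',i}\rangle=0$. It follows that $|X_{c,i}-X_{c',i}|^2=0$. Write $X_i$ for the common vector, and note that $|X_i|^2=\langle e,X_i\rangle$.

The Gram matrix of $e$ and the $X_i$ defines a functional on $R_2$ that is nonnegative on squares. On the variables of $c$, it agrees with the probability distribution $(|v_u|^2)_{u\in c}$ on satisfying assignments. By Proposition 8(i), it vanishes on every equation of $\mathcal Q^{(d)}$. Claim B shows that the SDF instance is feasible. ∎

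## 5. Exponential bit size: proof of Theorem 3

As in [Hak], proofs may use a twin variable $\bar x=1-x$ for each variable $x$. Polynomials are written as sums of monomials, and rationals are written as fractions in binary.

A PCR/$\mathbb Q$ refutation derives 1 from the clauses and the axioms $x^2-x$ and $x+\bar x-1$. Its rules are multiplication by a variable or twin, and linear combination $\alpha p+\beta q$. Its bit size includes the scalars $\alpha,\beta$.

### Step 1: a formula that is nearly consistent

Let $d$ be large, and let $\mathcal Q$ be the system
$$2t_0=1,\qquad t_{i+1}=t_i^2\quad(0\le i<d),\qquad t_d=0,$$
as in [RW, Hak]. Let $F$ be the formula that Proposition 8 gives for $\mathcal Q^{(d)}$. It has $O(d^5\log d)$ variables and clauses.

Put $\tau_i=2^{-2^i}$. Then
$$\begin{aligned}t_{i+1}-\tau_{i+1}&=(t_{i+1}-t_i^2)+(t_i+\tau_i)(t_i-\tau_i)\\&=(t_{i+1}-t_i^2)+(t_i-\tau_i)^2+2\tau_i(t_i-\tau_i).\end{aligned}$$
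By induction, the first identity gives a PCR derivation of $t_d-\tau_d$. The second gives an SOS proof of $t_d-\tau_d\ge0$. Both contradict $t_d=0$. By Proposition 8(i), $F$ has constant-degree refutations with polynomially many monomials in both systems.

The point $\tau$ violates only the last equation, and only by $2^{-2^d}$. By Lemma 9 and Proposition 8(ii), $F$ has a degree-$2d$ $\eta$-pseudoexpectation $L$ with
$$\eta=d^{O(d^2)}\,2^{-2^d}.$$

We now make $L$ exactly nonnegative on squares. Let $U$ be the uniform expectation on the $n_F$ variables of $F$. Expanding in the characters $\prod_{i\in S}(1-2x_i)$ and applying Cauchy–Schwarz gives
$$\|p\|^2\le\Gamma\,U(p^2)\quad(p\in R_d),\qquad\text{where }\Gamma=(9(n_F+1))^d.$$
Hence $L^*=(L+\eta\Gamma U)/(1+\eta\Gamma)$ is nonnegative on squares, and $|p|_*=L^*(p^2)^{1/2}$ is a seminorm on $R_d$.

Every clause satisfies $C^2=C$ and $L^*(C)\le\eta(1+\Gamma)$. So for large $d$,
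$$|1|_*=1,\qquad |C|_*\le\epsilon:=2^{-2^{d-2}}\quad(C\in F). \tag{4}$$
If $\mu$ takes values in $\{0,1\}$ and $\deg\mu+\deg p\le d$, then $p^2=(\mu p)^2+((1-\mu)p)^2$ gives
$$|\mu p|_*\le|p|_*. \tag{5}$$

### Step 2: the final formula

To handle refutations of high degree, we use the standard method of XOR substitution and random restriction (see [BS]).

First replace each variable of $F$ by one copy per occurrence, and link consecutive copies by two clauses expressing equality. In the resulting formula $F_1$, each variable occurs in at most five clauses.

Next define $F_2$ as follows.

- For every variable $v$ of $F_1$, introduce variables $v'$ and $v''$.
- For a clause $C$ of $F_1$ with variable set $A$, and for each $\alpha\in\{0,1\}^A$, compute the conjunctions $[A'=\alpha]$ and $[A''=\alpha]$. Each uses at most two AND gates, with new variables defined by clauses of width at most three.
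- Whenever $\alpha\oplus\beta$ falsifies $C$, include the clause $\neg[A'=\alpha]\vee\neg[A''=\beta]$.

The formula $F_2$ is a 3-CNF with $n=O(d^5\log d)$ variables.

The upper bounds transfer to $F_2$. The difference of two copies of a variable is a linear combination of equality clauses. So each clause of $F$, written in the first copies, is a constant-degree polynomial combination of clauses of $F_1$. After substituting $v=v'\oplus v''$, each clause of $F_1$ is implied by a bounded number of clauses of $F_2$ on a bounded number of variables. It is therefore a constant-degree polynomial combination of those clauses.

### Step 3: a random substitution

Each variable of $F_2$ stands for a conjunction involving at most three distinct variables of a single clause of $F_1$. Call these variables its *support*.

Independently for each variable $v$ of $F_1$, choose one of $v',v''$ and a bit $c$ uniformly at random. Set the chosen variable to $c$. Set the other to $v_0\oplus c$, where $v_0$ is the variable of $F$ of which $v$ is a copy. Extend this substitution $\rho$ to the gate variables and twins by their definitions.

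Under $\rho$, each clause of $F_2$ becomes either 0 or a clause of $F$. Each literal becomes a $\{0,1\}$-valued function of degree at most 3. It becomes identically zero with probability at least $4^{-3}$, and this event depends only on the choices made on its support.

Suppose the supports of the literals of a monomial cover more than $d/2$ variables. Take a maximal pairwise disjoint family of these supports, say with $f$ members. Every support meets this family, so all supports together cover at most $3f\cdot5\cdot3$ variables. Hence $f>d/90$, and the monomial survives $\rho$ with probability at most $(63/64)^{d/90}$.

Now suppose that $F_2$ has a refutation of bit size $s<(64/63)^{d/90}$. By the union bound, some $\rho$ turns every monomial written in it into a $\{0,1\}$-valued function of degree at most $d/2$. Fix such a $\rho$.

*SOS.* Apply $\rho$ and then $L^*$ to the refutation
$$-1=\sum_i c_is_i^2+\sum_C a_CC.$$
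The squares contribute a nonnegative amount. By (4) and (5), a monomial times a clause contributes at most $\epsilon$ in absolute value. The absolute values of the coefficients of the $a_C$ sum to at most $2^s$. Hence $1\le2^s\epsilon$.

*PCR.* After applying $\rho$, every axiom has seminorm at most $\epsilon$. By (5), multiplication by a literal does not increase the seminorm. A step $\alpha p+\beta q$ multiplies the largest seminorm so far by at most $(1+|\alpha|)(1+|\beta|)$. The product of all these factors is at most $2^s$. Again $1\le2^s\epsilon$.

In both cases $s\ge2^{d-2}$, a contradiction for large $d$. Therefore every refutation has bit size at least $(64/63)^{d/90}$. For large $d$ this exceeds $2^{n^{1/6}}$. ∎

## 6. The algorithm: proof of Theorem 4

We use linear programming and two further classical algorithms.

**Ellipsoid method** [GLS, Theorem 3.2.1]. Suppose we are given an exact separation oracle for a closed convex set $C\subseteq[-1,1]^r$ and a rational $v>0$. The method finds either a rational point of $C$ or an ellipsoid of volume at most $v$ containing $C$. It runs in oracle-polynomial time, and the number and size of its queries are polynomial in $r$ and the size of $v$.

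In the second case, the run is also a valid run for the polytope cut out of $[-1,1]^r$ by the inequalities that the oracle returned. So that polytope has volume at most $v$.

**Simultaneous approximation** [LLL, Proposition 1.39]. Given $a\in\mathbb Q^r$ and a rational $0<\gamma<1$, one can find in polynomial time $p\in\mathbb Z^r$ and an integer $q$ with
$$1\le q\le2^{r(r+1)/4}\gamma^{-r},\qquad\|qa-p\|_\infty\le\gamma.$$

The algorithm works in stages. Each stage either stops or adds one equation to the current system.

### Coordinates and cuts

Let $J\subseteq R_{2d}$ be the span of the products $ah$, where $h$ is a current equation and $\deg a+\deg h\le2d$. If $1\in J$, linear algebra gives a refutation and we stop.

Otherwise choose monomials $m_1,\dots,m_r$ such that $1,m_1,\dots,m_r$ is a basis of $R_{2d}/J$. For $u\in\mathbb R^r$, let $L_u$ be the functional with
$$L_u(J)=0,\qquad L_u(1)=1,\qquad L_u(m_i)=u_i.$$
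Let $K$ be the set of $u$ for which $L_u$ is a pseudoexpectation. This set is closed and convex, and $K\subseteq[-1,1]^r$ by (1).

A *cut* is an affine function of $u$ of one of two kinds: $1\pm u_i$, or $L_u(s^2g)$ for a rational term $s^2g$ allowed in a degree-$2d$ proof. Cuts are nonnegative on $K$. Given a rational $u$, symmetric Gaussian elimination on the matrices $(L_u(g\,x_Ax_B))_{A,B}$ either verifies that $u\in K$ or finds a cut that is negative at $u$. This takes polynomial time.

Every list of cuts below includes the cuts $1\pm u_i$. Such a list defines a polytope $\Pi\supseteq K$.

> **(Cert)** If $f\in R_{2d}$ is rational and $L_u(f)\ge0$ for all $u\in\Pi$, then a rational degree-$2d$ proof of $f\ge0$ can be computed in time polynomial in the size of the data.

To see this, use linear programming duality to write $u\mapsto L_u(f)$ as a nonnegative rational combination of the cuts and the constant 1. Two polynomials define the same affine function of $u$ exactly when they differ by an element of $J$. Together with (1), this gives the required proof.

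In particular, if the cuts found so far define an empty polytope, we obtain a refutation and stop in case (a). If $r=0$, a single membership test therefore ends the algorithm. So assume $r\ge1$.

### One stage

Set
$$\Lambda=2^{r^2}(8r)^r,\qquad\delta=\frac1{8(r+1)\Lambda}.$$
Run the ellipsoid method with $v=\delta^r$ on
$$C=\{u:\ u,\ u+\delta e_1,\dots,u+\delta e_r\in K\}.$$
The oracle tests these $r+1$ points. If a cut is violated at one of them, the oracle returns the corresponding translate of that cut.

If the method finds a point of $C$, then we know a rational simplex $\Delta\subseteq K$ of volume $\delta^r/r!$. We stop in case (b).

Otherwise let $\Pi$ be the polytope defined by the untranslated cuts that were found. We may assume that $\Pi$ is nonempty. It contains no cube $u+[-2\delta,2\delta]^r$. If it did, the cube $u+[-\delta,\delta]^r$ would satisfy all returned inequalities, and its volume exceeds $v$.

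**Finding a thin direction.** Normalize the nonconstant cuts as $\ell_i(u)=a_i\cdot u+b_i$ with $\|a_i\|_1=1$. Since $\Pi$ contains no such cube,
$$\max_u\min_i\ell_i(u)<2\delta.$$
The dual linear program is
$$\min\Big\{\sum_i\mu_ib_i:\ \mu\ge0,\ \sum_i\mu_i=1,\ \sum_i\mu_ia_i=0\Big\}.$$
Compute a basic optimal solution. It has at most $r+1$ nonzero entries, and $\sum_i\mu_i\ell_i$ is a constant less than $2\delta$. For an index $i$ with $\mu_i\ge1/(r+1)$, we obtain
$$0\le\ell_i\le2(r+1)\delta=\frac1{4\Lambda}\qquad\text{on }\Pi.$$

**Rounding it.** Apply simultaneous approximation to $a_i$ with $\gamma=1/(8r)$. This gives $1\le q\le\Lambda$ and $p\in\mathbb Z^r$ with $\|qa_i-p\|_1\le1/8$. Since $\|qa_i\|_1\ge1$, we have $p\ne0$. For $u,u'\in\Pi$,
$$|p\cdot(u-u')|\le q\,|a_i\cdot(u-u')|+\tfrac18\|u-u'\|_\infty\le\tfrac12.$$

Compute the range of $p\cdot u$ on $\Pi$, and let $c$ be an integer nearest to its midpoint. Put
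$$h=\sum_jp_jm_j-c.$$
Then $|L_u(h)|\le3/4$ on $\Pi$, so (Cert) gives proofs of $\frac34\pm h\ge0$. The polynomial $h$ is integer-valued on the cube, so it vanishes on every Boolean solution. Add the equation $h=0$ and start the next stage.

### Running time

Since $p\ne0$, we have $h\notin J$. So $\dim J$ increases at each stage, and there are at most $\dim R_{2d}+1$ stages.

Moreover, $|p_j|\le\Lambda+1$ and $|c|\le\|p\|_1+1$. These bounds depend only on $r\le\dim R_{2d}$, and not on the coefficients of earlier equations. Thus bit sizes do not compound from stage to stage, and the total time is polynomial.

### Optimization in case (b)

If $u\mapsto L_u(f)$ is constant, then $f$ differs from that constant by an element of $J$, and we are done. Otherwise put
$$B=\|f\|,\qquad\varepsilon'=\varepsilon/2,\qquad\theta=\frac{\varepsilon'}{2B+1}.$$
For a rational $\lambda\in[-B,B]$, run the ellipsoid method on $K\cap\{u:L_u(f)\le\lambda\}$ with $v=\frac12\theta^r\,\mathrm{vol}\,\Delta$.

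If it finds a point, we have a rational pseudoexpectation with $L(f)\le\lambda$.

If it does not, let $\Pi$ be defined by the cuts found, leaving out the inequality $L_u(f)\le\lambda$. We claim that $L_u(f)\ge\lambda-\varepsilon'$ on $\Pi$. Suppose some $u\in\Pi$ violates this. The simplex $(1-\theta)u+\theta\Delta$ lies in $\Pi$, and on it the objective is at most
$$(1-\theta)(\lambda-\varepsilon')+\theta B\le\lambda.$$
So this simplex satisfies all returned inequalities. Its volume is $2v$, a contradiction. By (Cert), we obtain a proof of $f\ge\lambda-\varepsilon'$.

Now bisect on $\lambda$. Maintain a proof of $f\ge\lambda_--\varepsilon'$ and a pseudoexpectation $L$ with $L(f)\le\lambda_+$. Start with $\lambda_\pm=\pm B$, using (1) and a vertex of $\Delta$. Stop when $\lambda_+-\lambda_-\le\varepsilon'$. Then $\lambda_--\varepsilon'\ge L(f)-\varepsilon$, so we have a proof of $f\ge L(f)-\varepsilon$. ∎

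**Remark.** Discreteness is essential in Theorem 4. The real system $\mathcal Q$ of Section 4 either has a solution with coordinates in $[-1,1]$ or has an infeasible degree-2 relaxation. An analogue of Theorem 4 for the solid cube would therefore put SDF in P.
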